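\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rad}{rad}

\title{A Springer theorem and uniform rationality over semilocal rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective scheme with retract rational fibres over a noetherian semilocal ring with infinite residue fields. We prove that $X$ has a section as soon as it has points over finite \'etale extensions of coprime degrees. The ring may be singular and of any characteristic. As consequences, we reduce Serre's question on zero-cycles for quasi-split simply connected and adjoint groups from such rings to fields, and we characterise the stably uniformly rational smooth projective morphisms.
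\end{abstract}

\section{Introduction}
In this paper $R$ is a noetherian semilocal ring with infinite residue fields, and $\m=\rad R$ is its Jacobson radical. Then the field $\kappa(\p)$ is infinite for every prime $\p$. The \emph{fibres} of an $R$-scheme are its fibres over all primes $\p$, each regarded over its own field $\kappa(\p)$. Varieties are geometrically integral.

Recall that a variety $X$ is \emph{stably rational} if some $X\times\A^m$ is rational. It is \emph{retract rational} if a dense open subset of $X$ is a retract of an open subset of an affine space. Over an infinite field the first property implies the second. Both concern only the generic point. In response to a question of Gromov \cite{Gromov}, Banecki showed that on a nonsingular variety they spread to every point:

\begin{thm}[\cite{B1,B2}]\label{thm_B}
Let $X$ be a nonsingular complex variety. If $X$ is retract rational, then it is covered by retracts of open subsets of affine spaces. If $X$ is stably rational, then some $X\times\C^m$ is covered by open sets isomorphic to open subsets of an affine space.
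\end{thm}

The two conclusions make sense over any base. For the first we use Saltman's reformulation \cite{Saltman}, which was extended to rings in \cite{GS}.

\begin{defi}
An $R$-scheme $X$ has the \emph{lifting property} if $X(B)\to X(B/J)$ is surjective for every semilocal $R$-algebra $B$ and every ideal $J\subset B$.

A morphism $X\to S$ is \emph{stably uniformly rational} if, for some $m$, the scheme $X\times\A^m$ is covered by open sets which are $S$-isomorphic to open subsets of affine spaces over $S$.
\end{defi}

\begin{que}\label{que_main}
For a smooth projective morphism, what has to be added to the rationality of the fibres in order to obtain these two properties?
\end{que}

Something has to be added. Either property produces Zariski local sections, and already over a complex surface with a node there is a smooth conic with rational fibres and no local section (Example \ref{exa}). This suggests the following numerical condition.

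\begin{defi}
An $R$-scheme $X$ has \emph{index one} if there are finite \'etale $R$-algebras $R_1,\dots,R_l$, of constant degrees with greatest common divisor $1$, such that $X(R_i)\neq\emptyset$ for all $i$.
\end{defi}

For quadrics over a field, Springer's odd degree theorem says that index one forces a point. Its extension to local domains is due to Panin and Rehmann \cite{PR}, and to all semilocal rings to Gille and Neher \cite{GN}. That extension is a main ingredient in the work on Colliot-Th\'el\`ene's conjecture on quadratic forms; see \cite{Panin}, and \cite{Tur} for recent progress. Its proofs rest on the algebra of quadratic forms. For other varieties, geometric methods tend to give points only over extensions of coprime degrees, as in the comb smoothing theorem of Bruneaux and Scavia \cite{BS} when the residue field is not large.

Our main result says that the passage from fields to semilocal rings needs nothing but rationality:

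\begin{thm}\label{main_thm}
Let $X$ be a smooth projective $R$-scheme with retract rational fibres. The following conditions are equivalent:
\begin{enumerate}
\item $X$ has index one,
\item $X(R)\neq\emptyset$,
\item $X$ has the lifting property.
\end{enumerate}
\end{thm}

Neither regularity of $R$ nor a group action on $X$ is assumed. Together with a second argument, the theorem answers the remaining half of Question \ref{que_main}:

\begin{thm}\label{thm_stable}
Let $S$ be a noetherian scheme with infinite residue fields, and let $X\to S$ be a smooth projective morphism with geometrically connected fibres. It is stably uniformly rational if and only if all its fibres are stably rational and $X$ has index one over every local ring of $S$.
\end{thm}

Thus, if $X\to S$ has a section, or if $S$ is local and henselian, stable uniform rationality can be checked fibre by fibre. This is a birational counterpart of Asanuma's structure theorem for fibrations in affine spaces \cite{Asanuma}.

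Theorem \ref{main_thm} also transfers to $R$ any statement of Springer type known over fields, provided that the varieties in question are retract rational once they have a point. For quadrics this gives a new proof of the theorem of Panin and Rehmann. For other homogeneous spaces we obtain the following, where the second part concerns Serre's question on zero-cycles of degree one on torsors.

\begin{cor}\label{cor_groups}
Let $G$ be a reductive group scheme over $R$.
\begin{enumerate}
\item $G$ has a parabolic subgroup of a given type if it has one over every $\kappa(\p)$ and over finite \'etale extensions of coprime degrees.
\item Let $G$ be quasi-split, and simply connected or adjoint. A $G$-torsor of index one is trivial if all its fibres are trivial. If $2\in R^\times$ and $G$ has no factor of type $E_8$, then every $G$-torsor of index one is trivial.
\end{enumerate}
\begin{proof}
The scheme of parabolic subgroups of a given type is smooth and projective. A fibre with a rational point is rational, by the big cell \cite[XXVI]{SGA3}. This gives the first part.

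For a torsor $E$ and a Borel subgroup $H\subset G$, Theorem \ref{main_thm} gives a section of $E/H$. So $E$ comes from an $H$-torsor. Such a torsor is trivial, because $H$ is an extension of a quasi-trivial torus by successive vector groups and $R$ is semilocal. Finally, over a field of characteristic different from $2$, a torsor with a zero-cycle of degree one under such a group without $E_8$ factors is trivial \cite{Black}.
\end{proof}
\end{cor}

The condition on the fibres in the first part cannot be dropped, by Parimala's example \cite{Parimala}.

Several tools below are borrowed. The way we clear denominators (Lemmas \ref{lem_corr} and \ref{lem_swap}) goes back to \cite{B1,B2}. Proposition \ref{prop_field} and Lemma \ref{lem_field} are versions of Theorem \ref{thm_B} for arbitrary scheme points. The main new step is Lemma \ref{lem_descent}, which descends rational curves from a henselisation. Its use of sections of a line bundle is reminiscent of Moret-Bailly's work on Skolem problems \cite{MB}.

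We do not treat finite residue fields, and we make no attempt to minimise $m$. In particular, we do not settle Questions 4.1 and 4.2 of \cite{B2}, which concern stabilisation by a single variable.

\section{Retractions and the lifting property}
In this section and the next, $X\subset\PP^N_R$ is a smooth closed subscheme with geometrically integral fibres, and $I\subset R[x_0,\dots,x_N]$ is its saturated homogeneous ideal. For a vector $u$, let $I(u)$ be the ideal generated by the values of the forms in $I$. A point of $X$ over a semilocal ring is given by a unimodular vector $u$ with $I(u)=0$, unique up to a unit. We use the same letter for the point and for the vector.

We shall often use the following remark:
\begin{equation}\label{eq_tors}
\text{if $g^k$ kills the $g$-power torsion of a ring $A$, then $g^kA$ has no $g$-power torsion.}
\end{equation}
In a noetherian ring such a $k$ always exists.

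\begin{defi}
A \emph{retraction} is a pair $(P,Q)$, where $Q$ is a form over $R$ and $P=(P_0,\dots,P_N)$ consists of forms of degree $\deg Q+1$, such that
\[
I(P)=0\qquad\text{and}\qquad P_i-Qx_i\in I\ \text{ for all } i.
\]
It is \emph{regular} at the points of $X$ where $Q$ does not vanish.
\end{defi}

Multiplying $P$ and $Q$ by the same form gives another retraction. Over a field, a retract rational $X$ has a retraction with $Q\notin I$. Indeed, extend the given map from $X$ to an affine space to a rational map on $\PP^N$, compose it with the map back to $X$, and clear denominators.

\begin{obs}\label{obs_equiv}
The following conditions are equivalent:
\begin{enumerate}
\item $X$ has the lifting property,
\item for each finite set of closed points of $X$, with semilocal rings $B$ in $\PP^N_R$ and $\OO$ in $X$, the tautological point of $X(\OO)$ lifts to $X(B)$,
\item for each finite set of points of $X$ there is a retraction regular on it.
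\end{enumerate}
\begin{proof}
Clearly (1) implies (2). Assume (2). To prove (3) we may specialise the points to closed ones, and change coordinates so that $x_0$ vanishes at none of them. Clearing the denominators of the lift and homogenising gives the required retraction.

Assume (3). Take a retraction regular at some point of each closed fibre. As the residue fields are infinite, $P(u)$ is unimodular for some $u\in R^{N+1}$. Hence $X(R)\ne\emptyset$.

Now let $p\in X(B/J)$. Using the section just found, extend $p$ to the maximal ideals of $B$ which do not contain $J$. In this way we reduce to $J\subset\rad B$. Take a retraction regular at the images of the closed points under $p$, and lift $p$ to any vector $u$ over $B$. Then $P(u)\equiv Q(p)p$ modulo $J$, so $P(u)$ is a lift of $p$.
\end{proof}
\end{obs}

A retraction is also useful where it is not regular, since it turns approximate lifts into exact ones:

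\begin{lem}\label{lem_corr}
Let $(P,Q)$ be a retraction, $B$ a noetherian semilocal $R$-algebra, and $p\in X(B/J)$. Suppose that $q\in\rad B$ reduces to $Q(p)$. Then for all large $c$ the following holds: if the image of $p$ in $X(B/(J+q^cB))$ lifts to $X(B)$, then so does $p$.
\begin{proof}
Put $A=R[x]/I$, and let $Q^k$ kill the $Q$-power torsion of $A$. Let $w$ be a vector of variables. Taylor's formula gives an identity over $A[w]$:
\[
P\bigl(x+Q(x)^{k+1}w\bigr)=Q(x)\rho(x,w),\qquad \rho(x,w)\equiv x \pmod{Q(x)^k(w)}.
\]
For a form $G\in I$, the element $G(\rho)$ is divisible by $Q^k$ and killed by a power of $Q$. By \eqref{eq_tors} we get $I(\rho)=0$.

Let $\sigma\in X(B)$ satisfy $\sigma\equiv p$ modulo $J+q^cB$, and put $d=c-k-1\geq1$. In $B/J$ the element $Q(\sigma)$ is a unit multiple of $q$. So $p\equiv\sigma+Q(\sigma)^{k+1}w$ modulo $J$, for some vector $w$ with entries in $q^dB$. Then $\sigma_1=\rho(\sigma,w)$ is a point of $X(B)$. In $B/J$ we have
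\[
Q(\sigma)\sigma_1=P(p)=Q(p)p=Q(\sigma)vp,\qquad\text{with } v\equiv1 \pmod{q^d}.
\]
Thus $\sigma_1-vp$ is killed by $q$ and divisible by $q^d$ in $B/J$. For large $c$ it vanishes, by \eqref{eq_tors}.
\end{proof}
\end{lem}

We need Gabber's presentation lemma in the following form.

\begin{lem}\label{lem_gabber}
Let $\OO$ be the semilocal ring of a smooth $n$-dimensional quasi-projective variety over an infinite field at finitely many closed points, and let $0\neq g\in\rad\OO$. There are a semilocal ring $\OO_0$ of $\A^n$ and a faithfully flat, essentially \'etale map $\OO_0\to\OO$, such that $\OO_0\to\OO/g^c\OO$ is surjective for all $c$.
\begin{proof}
Let $Z$ be the reduced zero set of $g$. By \cite[Theorem 3.1.1]{CTHK}, a neighbourhood of the points has an \'etale map $\varphi$ to an open subset of $\A^n$, which is a closed immersion on $Z$ and satisfies $\varphi^{-1}(\varphi(Z))=Z$. Let $\OO_0$ be the semilocal ring at the images of the points. It surjects onto $\OO/I_Z$, and the ideal of $\varphi(Z)$ generates $I_Z$. Hence it surjects onto every $\OO/I_Z^c$.
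\end{proof}
\end{lem}

\begin{prop}\label{prop_field}
A smooth projective retract rational variety over an infinite field has the lifting property.
\begin{proof}
We may assume that $\dim X>0$, and we verify condition (2) of Observation \ref{obs_equiv}. Let $p\in X(\OO)$ be the tautological point. Choose a retraction with $Q\notin I$. After multiplying it by a form, we may assume that $Q$ vanishes at the given points. So $q=Q(p)$ is a nonzero element of $\rad\OO$. Apply Lemma \ref{lem_gabber} to it.

Given $c\geq 1$, choose a vector $u$ over $\OO_0$ with $u\equiv p$ modulo $q^{c+1}\OO$. Then $Q(u)\OO=q\OO$, and faithful flatness gives $I(u)\subset Q(u)^{c+1}\OO_0$. Therefore $P(u)=Q(u)\sigma_0$ with $\sigma_0\equiv u$ modulo $Q(u)^c$. Since $\OO_0$ is a domain, $\sigma_0\in X(\OO_0)$.

Lift $\OO_0\to\OO$ to a map $\OO_0\to B$ by lifting the $n$ coordinates. The image of $\sigma_0$ in $X(B)$ lifts the class of $p$ modulo $q^c$. Lemma \ref{lem_corr} finishes the proof.
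\end{proof}
\end{prop}

\section{Descent of rational curves}
We now prove Theorem \ref{main_thm}. The implications $(3)\Rightarrow(2)\Rightarrow(1)$ are trivial, so assume that $X$ has index one and retract rational fibres.

As the residue fields of $R$ are infinite, each $R_i$ has the form $R[t]/(H_i)$ with $H_i$ monic. Write $1=\sum a_i\deg H_i$. Take $|a_i|$ general translates of each $H_i$, and multiply them together in two groups according to the sign of $a_i$. We obtain monic polynomials $F_1,F_2$ such that $t,F_1,F_2$ are pairwise comaximal and
\begin{equation}\label{eq_deg}
\deg F_1=\deg F_2+1,
\end{equation}
together with a point $\xi\in X(R[t]/(F))$, where $F=F_1F_2$.

For a noetherian semilocal $R$-algebra $B$, let $T_B$ be the localisation of $B[t]$ at the set $1+tF\,B[t]$. It is semilocal, and its radical contains $tF$ and $\rad B$.

\begin{defi}
A \emph{path} over $B$ is a point $\gamma\in X(T_B)$ whose restriction to $B[t]/(F)$ is $\xi$. Its \emph{endpoint} is $\gamma(0)\in X(B)$.

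An element $f\in\m$ is a \emph{denominator} if there is a retraction $(P,Q)$ over $R$ such that $Q(\xi)$ divides $f$ in $R[t]/(F)$.
\end{defi}

The plan is to construct paths over a henselisation, and then to undo the henselisation one denominator at a time. Recall that if $(B,\mathfrak a)$ is a henselian pair with $B$ semilocal, then every $B/\mathfrak a$-point of a smooth quasi-projective $B$-scheme lifts to $B$. Indeed, the point lies in an affine open subset, and \cite[Tag 07M7]{Stacks} applies.

\begin{lem}\label{lem_hensel}
Let $B$ be a noetherian semilocal $R$-algebra such that the pair $(B,\m B)$ is henselian. For every ideal $J$, every $p\in X(B/J)$ is the reduction of the endpoint of a path over $B$.
\begin{proof}
The ring $B_0=B/\m B$ is a product of algebras over the residue fields of $R$. By Proposition \ref{prop_field}, the class of $p$ modulo $J+\m B$ lifts to $B_0$. Gluing this lift with $p$ gives a point over $B/(J\cap\m B)$, which lifts to some $\sigma\in X(B)$.

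Next we construct a complete curve over $B_0$. Working on each factor, assume that $B_0$ is an algebra over one residue field $\kappa$. Choose a retraction of $X_\kappa$ regular at the images of the closed points under $\sigma$ and $\xi$. It defines a morphism
\[
r:\PP^N_\kappa\setminus W\to X_\kappa,\qquad \operatorname{codim}W\geq2,
\]
which is the identity on $X_\kappa\setminus\{Q=0\}$.

Put $e=\deg(tF)$. Let $u_0$ be the vector of polynomials of degree less than $e$ which equals $\sigma$ modulo $t$ and $\xi$ modulo $F$. Consider $u=u_0+tFw$ with $w\in B_0^{N+1}$. Fix a closed point of $\Spec B_0$. At each geometric point of $\PP^1$ outside $\{tF=0\}$, the vectors $w$ for which $u$ falls into the cone over $W$ (including the origin) form a set of codimension at least two. So a general $w$ gives a morphism $u:\PP^1\to\PP^N\setminus W$ of degree $e$. Choose $w$ general at all closed points, and put $\Gamma_0=r\circ u:\PP^1_{B_0}\to X$.

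Over each closed point, the composition
\[
\OO(e)^{N+1}\to u^*T_{\PP^N}\to\Gamma_0^*T_X
\]
is surjective at $t=0$. It follows that $H^1(\PP^1,\Gamma_0^*T_X(-e))=0$. Hence the scheme of morphisms $\PP^1_B\to X_B$ which restrict to $(\sigma,\xi)$ on $\{tF=0\}$ is smooth over $B$ along $\Gamma_0$ \cite[II.1.7]{Kollar}. So $\Gamma_0$ lifts to $B$, and the lift restricts to a path with endpoint $\sigma$.
\end{proof}
\end{lem}

The next lemma is the only place where \eqref{eq_deg} is used.

\begin{lem}\label{lem_descent}
Let $f$ be a denominator. Let $B$ be a noetherian semilocal $R$-algebra with $f\in\rad B$, and let $B'$ be its henselisation along $fB$. For every path $\gamma'$ over $B'$ and every $\nu$, there is a path $\gamma$ over $B$ with $\gamma\equiv\gamma'$ modulo $f^\nu$.
\begin{proof}
Let $(P,Q)$ be a retraction with $Q(\xi)\mid f$, and write $T=T_B$. Note that $T/f^jT=T_{B'}/f^jT_{B'}$ for all $j$.

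Represent $\gamma'$ by a vector of polynomials with $I(\gamma')=0$, which is unimodular modulo $tF$ and equal to $\xi$ modulo $F$. These data descend to an \'etale $B$-algebra $B_1$ with $B_1/fB_1=B/fB$. Let $U\subset\A^1_{B_1}$ be the open set where $\gamma'$ is unimodular. It contains $\{tF=0\}$.

By Zariski's main theorem, $\Spec B_1$ is open in $\Spec\overline B$ for some finite $B$-algebra $\overline B$. Define
\[
Y\subset\PP^1_{\overline B}\times_RX
\]
to be the scheme-theoretic closure of the graph of $\gamma'$ restricted to the subscheme $\{Q(\gamma')=0\}$ of $U$. Then $Y$ is projective over $B$, the form $Q$ vanishes on $Y$, and the part of $Y$ above $U$ is $\{Q(\gamma')=0\}$. Let $Y_1$ be the part above $\Spec B_1$.

The scheme $\Spec B_1/f^j=\Spec B/f^j$ is finite over $B$, so it is both open and closed in $\Spec\overline B/f^j$. Hence the reduction of $Y$ modulo $f^j$ is a disjoint union
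\[
Y_{1,j}\sqcup Y_{2,j},
\]
where $Y_{1,j}$ is the reduction of $Y_1$. Fix $k\geq1$ such that $f^k$ kills the $f$-power torsion of $\OO_Y$ and of $B$, hence also of $T$ and $T/FT$. Then fix $j\geq 2k+\nu$.

\begin{claim}\label{claim1}
There is a $B$-morphism $\tau:Y\to\PP^1_B$ which equals $t$ on $Y_{1,j}$ and $\infty$ on $Y_{2,j}$.
\begin{proof}
The subscheme $E=Y_1\cap\{F=0\}$ is $\Spec B_1[t]/(F,Q(\xi))$. It is killed by $f$. So it is finite over $B$, and therefore closed in $Y$.

By \eqref{eq_deg}, the quotient of the homogenisations of $F_1$ and $F_2$ is a nowhere vanishing section of $\OO_{\PP^1}(1)$ on $Y_1\setminus E$. Use it to glue $\OO_{\PP^1}(1)$ on $Y_1$ with the trivial bundle on $Y\setminus E$. This gives a line bundle $L$ on $Y$.

Write $t=t_1/t_0$. The pairs $(t_0,0)$ and $(t_1,1)$ are sections of $L$ on $Y_{1,i}\sqcup Y_{2,i}$, compatible as $i$ varies. By the theorem on formal functions, there are $s_0,s_1\in H^0(Y,L)$ which restrict to these pairs for $i=j$. They have no common zero, since $Y$ is proper over $B$ and $f\in\rad B$. Put $\tau=s_1/s_0$.
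\end{proof}
\end{claim}

\begin{claim}\label{claim2}
There is a vector $u$ over $T$ such that
\[
u\equiv\gamma'\pmod{f^{j-1}},\qquad u\equiv\xi\pmod F,\qquad I(u)\subset f^{j-k}Q(u)T.
\]
\begin{proof}
Let $D=Y\times_{\PP^1_B}\Spec T$, formed using $\tau$. It is proper over $T$. By Claim \ref{claim1}, its reduction modulo $f^j$ is $\Spec T/(f^j,Q(\gamma'))$, and this maps to $X$ by $\gamma'$. As $f\in\rad T$, the morphism $D\to\Spec T$ is finite, and by Nakayama's lemma it is a closed immersion. Thus $D=\Spec T/J$, where
\begin{equation}\label{eq_J}
J+f^jT=Q(\gamma')T+f^jT.
\end{equation}
The local rings of $D$ are local rings of $Y$. So $f^k$ kills the $f$-power torsion of $T/J$, which gives
\begin{equation}\label{eq_AR}
J\cap f^jT\subset f^{j-k}J.
\end{equation}

The projection $D\to X$ agrees with $\gamma'$ modulo $J+f^jT$. Hence there is a vector $u$ over $T$ which represents this projection modulo $J$ and equals $\gamma'$ modulo $f^j$. We have $Q(u)\in J$ and $I(u)\subset J\cap f^jT$. From \eqref{eq_J} and \eqref{eq_AR} we get
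\[
J=Q(u)T+f^{j-k}J.
\]
By Nakayama's lemma $J=Q(u)T$, and so $I(u)\subset f^{j-k}Q(u)T$.

Modulo $F$ we have $u\equiv\xi$ modulo $f^j$. So $Q(u)$ is a unit multiple of $Q(\xi)$ there, and in particular it divides $f$. Consequently $u-\xi\equiv f^{j-1}Q(u)w$ modulo $F$, for some vector $w$. Replace $u$ by $u-f^{j-1}Q(u)w$. This multiplies $Q(u)$ by a unit and preserves the inclusion above.
\end{proof}
\end{claim}

Since $P(u)\equiv Q(u)u$ modulo $I(u)$, Claim \ref{claim2} allows us to write
\[
P(u)=Q(u)\gamma,\qquad \gamma\equiv u\pmod{f^{j-k}}.
\]
The vector $\gamma$ is unimodular and congruent to $\gamma'$ modulo $f^\nu$. It remains to check that it is a path.

Let $\overline T$ be the quotient of $T$ by its $f$-power torsion. Then $F$ is a nonzerodivisor in $\overline T$. In $\overline T/F\overline T$ the element $Q(u)$ divides the nonzerodivisor $f$. So the annihilator $M$ of $Q(u)$ in $\overline T$ satisfies $M=FM$, and therefore $M=0$.

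For a form $G\in I$, the element $G(\gamma)$ is killed by a power of $Q(u)$. By the previous paragraph it is killed by a power of $f$. It is also divisible by $f^{j-k}$, so it vanishes by \eqref{eq_tors}. Hence $\gamma\in X(T)$.

Finally, modulo $F$ we have $Q(\xi)\gamma=P(\xi)=Q(\xi)\xi$. Thus $\gamma-\xi$ is killed by $f$ and divisible by $f^{j-k}$ in $T/FT$, so it is zero.
\end{proof}
\end{lem}

\begin{proof}[Proof of Theorem \ref{main_thm}]
We prove the lifting property by induction on $\dim R$. Let $\p$ be a nonmaximal prime. The hypotheses pass to $R_\p$, so $X$ has the lifting property over $R_\p$. Apply Observation \ref{obs_equiv} over $R_\p$, clear denominators, and multiply by an element of $\m\setminus\p$. We obtain:
\begin{itemize}
\item[$(*)$] For any finite set of points of $X$ above $\p$, there is a retraction over $R$ which is regular on this set and has $Q\in\m R[x]$.
\end{itemize}
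Apply $(*)$ to the points of the image of $\xi$ above $\p$. The norm of $Q(\xi)$ from $R[t]/(F)$ to $R$ is then a denominator outside $\p$. As $\p$ was arbitrary, there are denominators $f_1,\dots,f_l$ which generate an ideal with radical $\m$. If $\dim R=0$ we take $l=0$.

Let $B$ be a noetherian semilocal $R$-algebra with $\m B\subset\rad B$. By Observation \ref{obs_equiv}, it suffices to show that $X(B)\to X(B/J)$ is surjective for every ideal $J$.

Suppose first that $J\supset\m^\nu B$ for some $\nu$. Put $B^{(0)}=B$, and let $B^{(i)}$ be the henselisation of $B^{(i-1)}$ along $f_i$. These rings are noetherian and semilocal, and they all have the same quotient by $\m^\nu$. By \cite[Tag 0DYD]{Stacks} and induction, $B^{(i)}$ is henselian along $(f_1,\dots,f_i)$. So $B^{(l)}$ is henselian along $\m$.

Given $p\in X(B/J)$, Lemma \ref{lem_hensel} provides a path over $B^{(l)}$ whose endpoint reduces to $p$. Applying Lemma \ref{lem_descent} successively to $f_l,\dots,f_1$, we get such a path over $B$. Its endpoint lifts $p$.

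In general, suppose that surjectivity fails, and take $J$ maximal with this property. Let $p\in X(B/J)$ be a point with no lift. By the case just treated, some prime $\mathfrak q\supset J$ lies above a nonmaximal prime of $R$. Use $(*)$ to choose a retraction regular at $p(\mathfrak q)$, and lift $Q(p)$ to $q\in\m B$. Then $q\notin\mathfrak q$, so $J+q^cB$ strictly contains $J$ for every $c$. By maximality, $p$ lifts modulo each of these ideals. Lemma \ref{lem_corr} now gives a contradiction.
\end{proof}

\section{From retractions to charts}
In this section we deduce Theorem \ref{thm_stable}. Let $C$ be a noetherian ring, and let $Y$ be a smooth $C$-scheme of relative dimension $n$.

\begin{defi}
A point of $Y$ is \emph{plain} if it has a neighbourhood which is $C$-isomorphic to an open subset of $\A^n_C$. A section of $Y$ is \emph{plain} if it has such a neighbourhood, with the section corresponding to the zero section. A point or a section $y$ is \emph{stably plain} if $(y,0)$ is plain in some $Y\times\A^m$. We say that $Y$ has \emph{plain diagonal} if the diagonal is a plain section of the first projection $Y\times_CY\to Y$.
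\end{defi}

Open subsets of $\A^n_C$ have plain diagonal, by translation. All the charts below come from the next lemma, a variant of Danielewski's fibre product trick.

\begin{lem}\label{lem_swap}
Let $Y=\Spec A$, with $\Omega_{A/C}$ free. Let $g\in A$ be a nonzerodivisor such that $Y[1/g]$ has plain diagonal. There is an integer $\nu\geq1$ with the following property.

Let $\varphi:Y^\circ\to\A^n_C$ be \'etale on an open subset $Y^\circ\subset Y$. Let $Y'\subset\A^n_C$ be affine and open, and let $r:Y'\to Y^\circ$ be a $C$-morphism. Suppose that $g'=g\circ r$ is a nonzerodivisor and that
\[
y'-\varphi(r(y'))=g'(y')^\nu e(y'),\qquad e\in\OO(Y')^n.
\]
Then there is an open immersion from a neighbourhood of $\{e=0\}\times0$ in $Y'\times\A^n$ into $Y\times\A^n$, which restricts to $(r,0)$ on $\{e=0\}\times0$.
\begin{proof}
By assumption there is a morphism $a$ to $Y$, defined near $Y[1/g]\times0$ in $Y[1/g]\times\A^n$, such that $a(y,0)=y$ and $(y,v)\mapsto(y,a(y,v))$ is an open immersion. After a linear change of $v$ over $A[1/g]$, we may assume that the derivative of $a$ in $v$ at $v=0$ is a basis $\partial_1,\dots,\partial_n$ of the derivations of $A$.

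For $h\in A$, we can write
\[
h(a(y,v))=h(y)+\sum v_i\partial_ih(y)+h_1/h_2,
\]
with polynomials $h_1\in(v)^2$ and $h_2\in1+(v)$ over $A[1/g]$. Apply this to finitely many generators of $A$ and substitute $g^\nu v$ for $v$. For large $\nu$ we find that $\rho(y,v)=a(y,g(y)^\nu v)$ extends to a neighbourhood of $Y\times0$, and that
\begin{equation}\label{eq_rho}
h(\rho(y,v))\equiv h(y)+g(y)^\nu\sum v_i\partial_ih(y)\pmod{g^\nu(v)^2}.
\end{equation}
This congruence passes from the generators to all local functions $h$.

For $(y',v)$ near $Y'\times0$, put $y=\rho(r(y'),v)$. By \eqref{eq_rho}, we have $g(y)=\varepsilon g'(y')$ with $\varepsilon\equiv1$ modulo $(v)$. Moreover, the vector
\[
w=\frac{y'-\varphi(y)}{g(y)^\nu}\equiv\varepsilon^{-\nu}\bigl(e(y')-M(y')v\bigr)\pmod{(v)^2}
\]
is regular. Here $M$ is the Jacobian matrix of $\varphi$ at $r(y')$, which is invertible. Define $\Psi(y',v)=(y,w)$.

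The point $y'=\varphi(y)+g(y)^\nu w$ can be recovered from $\Psi(y',v)$. So a relative tangent vector killed by $d\Psi$ has $dy'=0$. At a point of $\{e=0\}\times0$ it then has $0=dw=-M\,dv$. Hence $\Psi$ is \'etale near $\{e=0\}\times0$.

Near $Y'[1/g']\times0$ we can also recover $v$, from $y=a(r(y'),g'(y')^\nu v)$. So $\Psi$ is a monomorphism on a dense open set. A separated \'etale morphism with this property is an open immersion. Indeed, the complement of the diagonal in its fibre square is open, and a generic point of that complement would project to generic points under both projections.
\end{proof}
\end{lem}

\begin{lem}\label{lem_field}
Let $X$ be a smooth projective stably rational variety over an infinite field. Then every point of $X$ is stably plain.
\begin{proof}
It suffices to treat a closed point $x$. Choose $m\geq1$ with $X\times\A^m$ rational. Let $Y$ be an affine neighbourhood of $y=(x,0)$ with free cotangent sheaf. Let $g\neq0$ vanish at $y$ and be such that $Y[1/g]$ is open in an affine space. Take $\nu$ from Lemma \ref{lem_swap}. Let $\varphi$ be the \'etale map given by Lemma \ref{lem_gabber} for $\OO=\OO_{Y,y}$.

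Write $\OO/g^{\nu+1}=\OO_0/J$. By Proposition \ref{prop_field}, the resulting point of $Y(\OO_0/J)$ lifts to $r\in Y(\OO_0)$. Then $\varphi\circ r$ is the identity modulo $J$, and $g'=g\circ r$ satisfies $g'\OO=g\OO$. Faithful flatness gives $J=g'^{\,\nu+1}\OO_0$. So Lemma \ref{lem_swap} applies, with $e$ vanishing at $\varphi(y)$.
\end{proof}
\end{lem}

The following is a stable analogue of the patching theorem of Bass, Connell and Wright \cite{BCW}.

\begin{lem}\label{lem_patch}
Let $C$ be a domain, let $Y$ be affine and integral, and let $\sigma$ be a section with $\sigma^*\Omega_{Y/C}$ free. If $\sigma$ is stably plain locally on $\Spec C$, then it is stably plain.
\begin{proof}
We show that the elements $a\in C$ such that $\sigma$ is stably plain over $C_a$ form an ideal. After localising $C$, this reduces to proving the lemma when $\sigma$ is stably plain over $C_a$ and $C_b$, where $a+b=1$ and $ab\neq0$. Replacing $Y$ by $Y\times\A^m$, we may assume that $\sigma$ is plain over both.

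Let $\mathfrak i$ be the ideal of $\sigma$, and let $z=(z_1,\dots,z_n)$ lift a basis of $\mathfrak i/\mathfrak i^2$. Shrink $Y$ around $\sigma$ so that the $dz_i$ are a basis of $\Omega_{Y/C}$. The chart over $C_a$ gives $g\in\OO(Y)$ such that $g(\sigma)=a^k$, with $k\geq1$, and $Y[1/g]$ is open in $\A^n_C$. Take $\nu$ from Lemma \ref{lem_swap}.

Let $\theta$ be a chart over $C_b$, normalised so that $\theta\equiv z$ modulo $\mathfrak i^2$. Choose $\beta\in C$ divisible by a high power of $b$, with $\beta\equiv1$ modulo $a^{k\nu}$. As in the proof of Lemma \ref{lem_swap}, the map
\[
r(y')=\theta^{-1}(\beta y')
\]
extends to a neighbourhood of the zero section of $\A^n_C$, and $r(0)=\sigma$.

Let $\mathcal A=(1+\mathfrak i)^{-1}\OO(Y)$. In $\mathcal A/g^\nu$ the element $a$ lies in the radical. So $b$ and $\beta$ are units there, and $\theta/\beta$ is defined. It is congruent to $z$ modulo $(g^\nu)+\mathfrak i^2$, because $a^{k\nu}\mathfrak i\subset(g^\nu)+\mathfrak i^2$. Hence there is $\varphi\in\mathcal A^n$ with
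\[
\varphi\equiv z\pmod{\mathfrak i^2},\qquad\varphi\equiv\theta/\beta\pmod{g^\nu}.
\]
It is \'etale along $\sigma$. Near the zero section we have $y'-\varphi(r(y'))=g'(y')^\nu e(y')$ for some $e$. Setting $y'=0$ gives $a^{k\nu}e(0)=0$, so $e(0)=0$. By Lemma \ref{lem_swap}, the section $(\sigma,0)$ of $Y\times\A^n$ is plain.
\end{proof}
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm_stable}]
The conditions are necessary. For the fibres this is clear. For the index, note that an open subset of $\A^n$ over $\OO_{S,s}$ which meets the closed fibre has a section.

Conversely, let $x\in X$ lie above $s$, and put $R=\OO_{S,s}$. By Theorem \ref{main_thm}, $X$ has the lifting property over $R$ and its quotients. We show that $x$ is stably plain over $R$. By noetherian induction, we may assume that this holds over every nonzero proper quotient of $R$.

Plainness of a point persists under nilpotent thickenings of the base, since any lift of a chart is \'etale and universally injective. So we may assume that $R$ is reduced. By Lemma \ref{lem_field} we may assume that it is not a field.

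Let $Y$ be an affine neighbourhood of $x$ in $X_R$ with free cotangent sheaf, and let $\eta$ be a generic point of $\Spec R$. By Lemma \ref{lem_field} and translation, the diagonal of $Y_\eta\times Y_\eta\to Y_\eta$ is stably plain locally on $Y_\eta$. By Lemma \ref{lem_patch} it is stably plain. Translating in the new variables, we see that $Y_\eta\times\A^m$ has plain diagonal for all large $m$.

There are finitely many $\eta$, so we can spread this out. We find a nonzerodivisor $f\in\m$ such that $(Y\times\A^m)[1/f]$ has plain diagonal for all large $m$. By the induction hypothesis, we can also take $m$ so large that $(x,0)$ is plain over $R/f$. Rename $Y\times\A^m$ as $Y$, and $(x,0)$ as $y$.

Take $\nu$ from Lemma \ref{lem_swap} for $g=f$. The point $y$ is plain over $R/f^{\nu+1}$. So there is a map $\varphi$ to $\A^n_R$ which is \'etale near $y$ and is an open immersion modulo $f^{\nu+1}$. By the lifting property, its inverse modulo $f^{\nu+1}$ lifts to a germ $r$ at $\varphi(y)$. Lemma \ref{lem_swap} applies, with $e$ divisible by $f$. It shows that $(y,0)$ is plain, which completes the induction.

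These charts spread out over $S$. By quasi-compactness, for a single $m$ all points of $X\times0\subset X\times\A^m$ are plain. Finally, take any point of $X\times\A^m$ above $x$. As $\kappa(s)$ is infinite, a translation by a suitable vector in $\OO_{S,s}^m$ moves it into a chart around $(x,0)$. So it is plain as well.
\end{proof}

\section{On the index}
Unlike the existence of a section, index one can sometimes be verified by intersection theory alone.

\begin{obs}
Let $X$ be smooth and projective over a local ring $R$ as above. If the Chern numbers of the closed fibre have greatest common divisor $1$, then $X$ has index one.
\begin{proof}
Let $X'$ be the bundle of full flags in the relative tangent bundle of $X$. By the splitting principle, each Chern number is an integer combination of intersection numbers of line bundles of $X'$ on the closed fibre. Every line bundle is a difference of two very ample ones. By Bertini's theorem, an intersection number of very ample bundles is the degree of a finite \'etale $R$-scheme in $X'$.
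\end{proof}
\end{obs}

For such families, over any base, Theorems \ref{main_thm} and \ref{thm_stable} involve only the fibres. In general the index is a real obstruction, as a classical type of example shows.

\begin{exa}\label{exa}
Let $a,b\in\C[y,z]$ be very general polynomials of degree $4$. Let $R$ be the local ring at the origin of the surface $w^2=ay^2+bz^2$, which has a node there. Consider the smooth conic
\[
X=\{W^2=aY^2+bZ^2\}\subset\PP^2_R.
\]
All its fibres are rational: the closed fibre is a complex conic, and the others contain the point $(w:y:z)$.

The surface is a chart of the double plane branched along a very general sextic with one node. Its minimal resolution is a K3 surface whose Picard group is generated by the pullback of a line and the exceptional curve $\ell$. Thus every line bundle has even degree on $\ell$.

Above $\Spec R$, the point $(w:y:z)$ defines a morphism $\tau$ from the resolution to $X$, which maps $\ell$ isomorphically onto the closed fibre. If $X$ had a section $\sigma$, then $\tau^*\OO_X(\sigma)$ would extend to a line bundle of degree one on $\ell$. Hence $X(R)=\emptyset$.
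\end{exa}

\end{document}
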